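\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.2cm]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\Z{\mathbb Z}
\newcommand\T{\mathcal T}
\newcommand\K{\mathcal K}
\newcommand\ot{\otimes}
\newcommand\proof{\noindent Proof : }
\newcommand\Eproof{\hfill$\square$\medskip}

\begin{document}
\begin{center}
{\Large\bf Complete metric approximation and strong solidity\\[1mm] for all tracial Yang-Baxter deformations}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\bf Abstract.} We show that the $C^*$-algebra generated by the gaussians of a tracial Yang-Baxter operator of norm less than one has the complete metric approximation property, in every dimension. This answers a question of Nou. We deduce that the corresponding von Neumann algebra is strongly solid. Our main tool is an inversion formula for Wick ordering. In finite dimension we also prove that the Fock representation of the deformed commutation relations is faithful, and that their universal $C^*$-algebra is the Cuntz-Toeplitz algebra. For the $q$-relations, this settles the conjecture of J\o rgensen, Schmitt and Werner.

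\medskip
\noindent{\small AMS classification : 46L65, 46L10, 46L07. Keywords : Yang-Baxter operator, approximation property, strong solidity, Wick algebra.}

\section{Introduction}

Let $H_\R$ be a real Hilbert space, $H$ its complexification, and $T$ a tracial Yang-Baxter operator on $H\ot H$ with $\|T\|<1$. Bo\.zejko and Speicher \cite{BS} attached to $T$ a family of deformed gaussians. We write $C_T^*$ and $\Gamma_T$ for the $C^*$-algebra and the von Neumann algebra they generate. Nou \cite{N} proved that $\Gamma_T$ is not injective when $\dim H\ge2$, and left open whether $C_T^*$ has the completely bounded approximation property.

The answer is known when $T$ is a weighted flip. For $q$-gaussians, Avsec \cite{A} obtained the complete metric approximation property (CMAP) and, in finite dimension, strong solidity; see also \cite{W,DP}. Mixed $q$-gaussians are treated in \cite{JZ}, and $q$-Araki-Woods algebras in \cite{ABW,I2}. We prove the following for general $T$.
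\begin{itemize}
\item In every dimension, $C_T^*$ has the CMAP, $\Gamma_T$ has the weak$^*$ CMAP, and the $C^*$-algebra $\T$ generated by the creation operators is nuclear (Theorem 1).
\item For $H$ separable, $\Gamma_T$ is strongly solid: the normalizer of any diffuse injective subalgebra generates an injective algebra (Theorem 2).
\item For $2\le\dim H<\infty$, and without traciality, the universal $C^*$-algebra of the $T$-commutation relations acts faithfully on the Fock space and is isomorphic to the Cuntz-Toeplitz algebra (Theorem 3).
\end{itemize}
The last statement was proved for $\|T\|<\sqrt2-1$ in \cite{JSW1,JSW2}, and conjectured there for all the $q$-relations with $|q|<1$. Kuzmin \cite{Ku} identified the image of the $q$-relations in the Fock representation, leaving faithfulness open.

For weighted flips, finite rank approximations come from the second quantization of projections of $H$. This tool is missing in general. For instance, let $H=\C^m\oplus H'$, let $A_1,\dots,A_m$ be real symmetric contractions of $H'$, and set
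$$T(e_i\ot\xi)=qA_i\xi\ot e_i,\qquad T(\xi\ot e_i)=q\,e_i\ot A_i\xi\qquad(\xi\in H'),$$
with $T=0$ on $\C^m\ot\C^m$ and on $H'\ot H'$. This operator is tracial, and both sides of the braid relation vanish. If the $A_i$ act irreducibly, no subspace $K$ with $\C^m\subsetneq K\subsetneq H$ has $T(K\ot K)\subset K\ot K$.

Our idea is the following. Every operator $X$ on the Fock space has a Wick symbol $\widehat X$, given by an alternating sum whose $j$-th term is of size $q^{j(j-1)/2}$. Such sums go back to \cite{A,W}; here they come from the antipode of the braided tensor algebra. We cut the symbol down by a finite rank projection $p$ of $H$, although $p$ has no relation to $T$. The resulting maps need not be completely positive. But the compact operators define a central projection in the bidual, and because of this the defect tends weakly to zero as $p\to1$. Convex combinations then remove it.

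The next section fixes the notation, answers a second question of \cite{N} (Lemma 1), and describes the free case. Section 3 contains the approximation theorem and Section 4 strong solidity. The last section deals with the commutation relations. We do not treat the von Neumann algebras of non tracial deformations.

\section{Preliminaries}

Scalar products are linear in the second variable. We fix $0<q<1$ and a selfadjoint operator $T$ on $H\ot H$ with $\|T\|\le q$ and $T_1T_2T_1=T_2T_1T_2$. Here $T_i$ is $T$ acting on the legs $i,i+1$. For a permutation $w$, let $\varphi(w)$ be the product of the $T_i$ along a reduced expression of $w$, and let $P_n=\sum_{w\in\mathfrak S_n}\varphi(w)$. We denote by $F_n$ the space $H^{\ot n}$ with the scalar product $\langle\cdot,P_n\cdot\rangle$. The Fock space is $F=\bigoplus_nF_n$, with $F_0=\C\Omega$, and $\pi_n$ is the projection onto $F_n$. Unless otherwise stated, norms and adjoints refer to these scalar products.

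Let $J_{k,l}:F_k\ot F_l\to F_{k+l}$ be concatenation. By results of Bo\.zejko recalled in \cite[Section 2]{N}, it is invertible, and there are constants $C,\kappa\ge1$ depending only on $q$ such that
\begin{equation}\label{J}
\|J_{k,l}\|^2\le C,\qquad \|J_{1,l}^{-1}\|^2\le\kappa,\qquad\|J_{k,1}^{-1}\|^2\le\kappa .
\end{equation}
As a linear map on $H^{\ot k+l}$, the adjoint $J_{k,l}^*=(P_k\ot P_l)^{-1}P_{k+l}$ is the sum of the $\varphi(w)$ over the permutations $w$ with no left descent other than $k$. Put $c_0=1$ and $c_k=T_1\cdots T_k$. Then $J_{1,n}^*=c_0+\dots+c_n$, and therefore
\begin{equation}\label{split}
J_{1,k+l-1}^*=J_{1,k-1}^*\ot1+(c_k\ot1)(1_k\ot J_{1,l-1}^*).
\end{equation}
The braid relation gives $c_k(P_k\ot1)=(1\ot P_k)c_k$, so that
\begin{equation}\label{c}
\|c_k:F_k\ot H\to H\ot F_k\|\le q^k.
\end{equation}

The following lemma shows that the constants $D_{q,n,k}$ of \cite[Lemma 1]{N} can be taken independent of $n$ and $k$. It is needed only in Section 5.

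\begin{lem}
We have $\sup_{k,l}\|J_{k,l}^{-1}\|<\infty$.
\end{lem}

\proof Let $Q_{k,l}=J_{k,l}^*J_{k,l}$ and $D_{k,l}=\|Q_{k,l}^{-1}\|$. This number is also the spectral radius of $Q_{k,l}^{-1}$. On $H^{\ot k+l+1}$ we have $(1\ot Q_{k,l})Q_{1,k+l}=(Q_{1,k}\ot1)Q_{k+1,l}$. By (\ref{split}), $Q_{k+1,l}$ is thus similar to $(1\ot Q_{k,l})(1+E)$, where
$$E=(c_{k+1}\ot1)(1_{k+1}\ot Q_{1,l-1})(Q_{1,k}^{-1}\ot1).$$
As an operator on $H\ot F_k\ot F_l$, $E$ is obtained by applying successively $(J_{1,k}^*)^{-1}$, $J_{1,l-1}^*$, $c_{k+1}$, $J_{k,1}^{-1}$ and $J_{1,l-1}$ to the appropriate legs. Hence $\|E\|\le C\kappa q^{k+1}$, and $D_{k+1,l}\le(1-C\kappa q^{k+1})^{-1}D_{k,l}$ for large $k$. For each fixed $k$, $\sup_lD_{k,l}$ is finite by (\ref{J}). The result follows.\Eproof

For $\xi\in F_k$, the creation operator is $a^*(\xi)\eta=\xi\ot\eta$. We write $a(\xi)$ for its adjoint, and $\T$ for the unital $C^*$-algebra generated by these operators. For $x\in B(F_l,F_k)$ and $y\in B(F_n,F_m)$, put
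$$x*y=J_{k,m}(x\ot y)J_{l,n}^*.$$
This product is associative. It extends to infinite matrices $(x_{kl})$ with $x_{kl}\in B(F_l,F_k)$, since each entry of a product is a finite sum, and its unit is $\pi_0$. We identify $X\in B(F)$ with the matrix $X_{kl}=\pi_kX\pi_l$.

Let $J_k=\bigoplus_mJ_{k,m}:F_k\ot F\to F$. For $x\in B(F_l,F_k)$ and $Y\in B(F)$ we have $x*Y=J_k(x\ot Y)J_l^*$. In particular $|\xi\rangle\langle\eta|*Y=a^*(\xi)Ya(\eta)$. Wick ordering is the normal map
$$U(x)=x*1,$$
where $1$ is the identity of $F$. Its cb-norm on each $B(F_l,F_k)$ is at most $C$.

\medskip
The operator $T$ is tracial if, in an orthonormal basis of $H_\R$, the coefficients $t_{ij}^{sr}=\langle e_s\ot e_r,T(e_i\ot e_j)\rangle$ satisfy $t_{ij}^{sr}=t_{si}^{rj}$. The gaussians are $a^*(f)+a(f)$, $f\in H_\R$. For tracial $T$ we use the following facts from \cite{BS,K} and \cite[Section 2]{N}.

The vacuum state $\tau$ is a faithful trace on $\Gamma_T$, and $F=L^2(\Gamma_T)$. Right multiplication by the gaussian of $f$ is $a_r^*(f)+a_r(f)$, where $a_r^*(f)\eta=\eta\ot f$. For $\xi\in F_n$ there is a unique $W(\xi)\in C_T^*$ with $W(\xi)\Omega=\xi$, and these Wick products span a dense subspace of $C_T^*$. We have $W(\xi)^*=W(\xi^\sharp)$, where $\sharp$ is the antiunitary involution $f_1\ot\dots\ot f_n\mapsto\bar f_n\ot\dots\ot\bar f_1$. The Wick formula reads
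\begin{equation}\label{wick}
W(\xi)=\sum_{k+l=n}U(x_{kl}),\qquad x_{kl}=\sum_i|\xi_i'\rangle\langle\xi_i''^{\,\sharp}|\quad\text{if}\quad J_{k,l}^*\xi=\sum_i\xi'_i\ot\xi''_i .
\end{equation}
The $x_{kl}$ are Hilbert-Schmidt operators. Finally, Bo\.zejko's inequality states that
\begin{equation}\label{boz}
\|W(\xi)\|\le C^{3/2}(n+1)\|\xi\|.
\end{equation}

\medskip
We close this section with the free case, which is the model for the proof. If $T=0$, then $*$ is the tensor product, and $X=\widehat X*1$ with $\widehat X_{kl}=X_{kl}-X_{k-1,l-1}\ot1_H$. For a finite rank projection $p$ and $0<r<1$ we get
$$\sum_{k,l}r^{k+l}U(p^{\ot k}\widehat X_{kl}\,p^{\ot l})=\sum_{k,l}r^{k+l}(p^{\ot k}X_{kl}\,p^{\ot l})*(1-r^2U(p)).$$
The left side respects Wick products. The right side is completely positive in $X$, because $U(p)$ is a projection. For general $T$, the analogous identity and the positivity will hold only in the limit $p\to1$.

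\section{Wick symbols and the approximation property of $C_T^*$}

Let $w_j$ be the longest element of $\mathfrak S_j$, let $S_j=(-1)^j\varphi(w_j)\in B(F_j)$, and let $S=\bigoplus_jS_j$. The braid relation gives $\varphi(w_j)T_i=T_{j-i}\varphi(w_j)$, so $S_j$ commutes with $P_j$. Hence $S_j$ is selfadjoint on $F_j$, with $\|S_j\|\le q^{j(j-1)/2}$.

\begin{lem}
We have $1*S=S*1=\pi_0$. Consequently, the symbol $\widehat X=X*S$ of $X\in B(F)$ is the unique matrix such that $X=\widehat X*1$. Its entries
\begin{equation}\label{sym}
\widehat X_{kl}=\sum_{j\le\min(k,l)}X_{k-j,l-j}*S_j
\end{equation}
are normal completely bounded functions of $X$.
\end{lem}

\proof Fix $n\ge1$. For $1\le m\le n$, let $\beta_m$ be the sum of the $\varphi(w)$ over the $w\in\mathfrak S_n$ whose left descent set is $\{n-m+1,\dots,n-1\}$. Let $\beta_0=\beta_{n+1}=0$.

Every permutation is uniquely a product $uv$, with $u\in\mathfrak S_{n-j}\times\mathfrak S_j$ and $v$ having no left descent other than $n-j$. The lengths add, and $uv$ and $u$ have the same left descents apart from $n-j$. Taking $u=1\times w_j$, we obtain
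$$J_{n-j,j}(1\ot S_j)J_{n-j,j}^*=(-1)^j(\beta_j+\beta_{j+1}).$$
The sum over $0\le j\le n$ vanishes, so $1*S=\pi_0$. As $S_0=\pi_0$, the matrix $S$ also has a right inverse, constructed degree by degree. By associativity this inverse is $1$. The other assertions follow.\Eproof

\begin{lem}
For $\xi\in H$ and $x\in B(F_l,F_k)$, put
$$\partial_\xi x=(\langle\xi|\ot1)\,c_k\,(x\ot1_H)J_{l,1}^*\in B(F_{l+1},F_k).$$
Then
\begin{equation}\label{leib}
a(\xi)U(x)=U(a(\xi)x)+U(\partial_\xi x),
\end{equation}
\begin{equation}\label{tel}
a(\xi)S_{j+1}+\partial_\xi S_j=0\qquad(j\ge0).
\end{equation}
If $T$ is tracial, $\partial_\xi$ preserves compact operators, and $\T$ is the closed span of the $U(x)$ with $x$ compact.
\end{lem}

\proof Since $a(\xi)=(\langle\xi|\ot1)J_1^*$, formula (\ref{split}) gives
$$a(\xi)J_k=J_{k-1}(a(\xi)\ot1)+J_k\big((\langle\xi|\ot1)c_k\ot1\big)(1\ot J_1^*).$$
Multiply on the right by $(x\ot1)J_l^*$ and use $(1\ot J_1^*)J_l^*=(J_{l,1}^*\ot1)J_{l+1}^*$. This proves (\ref{leib}). By Lemma 2, $\sum_jU(S_j)=\pi_0$, and $a(\xi)\pi_0=0$. Applying (\ref{leib}) and taking symbols yields (\ref{tel}).

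Assume that $T$ is tracial. For $\eta\in F_k$, consider $y_{\xi,\eta}=(\langle\xi|\ot1)c_k(|\eta\rangle\ot1):H\to F_k$. We claim that it is compact. This is clear for $k=0$. For $k=1$ and basis vectors $\xi=e_i$, $\eta=e_j$, its matrix is $(t_{js}^{ir})_{r,s}=(t_{ij}^{rs})_{r,s}$, which is square summable. The case $k=1$ follows by linearity and continuity. If $\eta=\eta_1\ot\eta'$ with $\eta_1\in H$, then
$$y_{\xi,\eta}=(y_{\xi,\eta_1}\ot1)\,c_{k-1}(|\eta'\rangle\ot1).$$
We approximate $y_{\xi,\eta_1}$ by finite rank operators and conclude by induction.

Now $\partial_\xi(|\eta\rangle\langle\zeta|)=y_{\xi,\eta}(\langle\zeta|\ot1)J_{l,1}^*$ is compact, so $\partial_\xi$ preserves compact operators. By (\ref{leib}), the closed span in the statement is stable under left multiplication by $a(\xi)$, and clearly also by $a^*(\xi)$. It contains $1$ and lies in $\T$, so it equals $\T$.\Eproof

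From now on in this section, $T$ is tracial. Let $p$ run over the directed set of finite rank projections of $H$ commuting with the conjugation. Let $e_k=e_k(p)$ be the orthogonal projection of $F_k$ onto $(pH)^{\ot k}$, and $e=\bigoplus_ke_k$. For each $k$, $e_k$ increases to $1$.

The word ``weakly'' will always refer to the Banach space weak topology. For a Hilbert space $E$, the bidual of the compact operators is a central summand of $B(E)^{**}$, normally isomorphic to $B(E)$. So a bounded net of compact operators which converges $*$-strongly on $E$ also converges $*$-strongly in $B(E)^{**}$. If the limit on $E$ is zero, so is the limit in the bidual.

\begin{lem}
Let $0<r<1$ and $Z_p=\sum_{j\ge0}r^{2j}U(e_jS_je_j)\in\T$. The negative part $(Z_p)_-$ tends weakly to zero.
\end{lem}

\proof Restrict $U$ to the compact operators from $F_l$ to $F_k$, and let $\overline U:B(F_l,F_k)\to B(F)^{**}$ be the weak$^*$ continuous extension of this restriction. In infinite dimension it differs from $U$. The map $x\mapsto x\ot1$ is a $*$-homomorphism, so the preceding observation shows that the bounded selfadjoint net $(Z_p)$ converges strongly in $B(F)^{**}$ to
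$$Z=\sum_jr^{2j}\,\overline U(S_j).$$
Continuous functional calculus is strongly continuous on bounded sets. It is therefore enough to prove that $Z\ge0$.

Consider $\widetilde H=H\ot\C^2$ with the Yang-Baxter operator $\widetilde T=T\ot{\rm flip}$, and mark the associated objects with a tilde. For a unit vector $v\in\R^2$, define $V_v:F\to\widetilde F$ by tensoring each leg with $v$. Both $V_v$ and its adjoint for the undeformed scalar products intertwine $T_i$ and $\widetilde T_i$. Hence $V_v$ is an isometry with that same adjoint, and $V_v$ and $V_v^*$ intertwine the maps $J_{k,l}$, as well as their adjoints. Moreover, $\widetilde c_k$ moves the last $\C^2$-leg to the first position unchanged. It follows that
$$\widetilde a(\xi\ot v)V_vxV_v^*=V_v(a(\xi)x)V_v^*,\qquad\widetilde\partial_{\xi\ot v}(V_vxV_v^*)=V_v(\partial_\xi x)V_v^*.$$
Put $U_v(x)=\widetilde U(V_vxV_v^*)$. By (\ref{leib}) for $\widetilde T$,
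\begin{equation}\label{leibv}
\widetilde a(\xi\ot v)U_v(x)=U_v(a(\xi)x)+U_v(\partial_\xi x).
\end{equation}

Define $\overline U_v$ from $U_v$ as above, with values in $B(\widetilde F)^{**}$. The maps $x\mapsto a(\xi)x$ and $\partial_\xi$ are weak$^*$ continuous and preserve compact operators. Thus (\ref{leibv}) also holds for $\overline U_v$. Consider the selfadjoint element
$$Q=\sum_{j\ge0}\overline U_v(S_j),$$
where the series converges in norm. By (\ref{tel}), $\widetilde a(\xi\ot v)Q=0$ for all $\xi\in H$. So $U_v(x)Q=0$ for every compact $x\in B(F_j)$ with $j\ge1$, and hence $\overline U_v(S_j)Q=0$ for $j\ge1$. Since $\overline U_v(S_0)=1$, we get $Q^2=Q$. In particular $Q\ge0$.

Take $v=(r,\sqrt{1-r^2})$ and $v_0=(1,0)$. For $x\in B(F_j)$ we have $V_{v_0}^*U_v(x)V_{v_0}=r^{2j}U(x)$. Therefore $Z=V_{v_0}^*QV_{v_0}\ge0$.\Eproof

Recall that a $C^*$-algebra has the CMAP if its identity map is a pointwise norm limit of finite rank complete contractions. For the weak$^*$ CMAP, the maps are required to be normal and to converge pointwise $\sigma$-weakly.

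\begin{thm}
Let $T$ be a tracial Yang-Baxter operator with $\|T\|<1$, on a Hilbert space of any dimension. Then $C_T^*$ has the CMAP, $\Gamma_T$ has the weak$^*$ CMAP, and $\T$ is nuclear.
\end{thm}

\proof Let $g_k=P_k^{-1}p^{\ot k}P_k$, which is the adjoint of $p^{\ot k}$ in $B(F_k)$. For fixed $k$, this is a bounded net of finite rank operators converging $*$-strongly to $1$. Fix $0<r<1$ and $n\ge0$, and define
$$\Lambda_p:B(F)\to\T,\qquad\Lambda_p(X)=\sum_{k+l\le n}r^{k+l}\,U(g_k\widehat X_{kl}\,g_l^*).$$
This map is unital, normal and of finite rank.

\smallskip
{\it Step 1 : action on Wick products.} For a compact $x\in B(F_l,F_k)$ with $k+l\le n$, we have, in norm,
\begin{equation}\label{conv}
\Lambda_p(U(x))=r^{k+l}U(g_kxg_l^*)\longrightarrow r^{k+l}U(x).
\end{equation}
The operators $p^{\ot k}$ are compatible with concatenation and commute with $\sharp$. Taking adjoints, we find that $J_{k,l}^*g_{k+l}=(g_k\ot g_l)J_{k,l}^*$ and that $g_l$ commutes with $\sharp$. By (\ref{wick}) and normality,
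\begin{equation}\label{onW}
\Lambda_p(x)=\sum_{m\le n}r^m\,W(g_m\pi_mx\Omega)\qquad(x\in\Gamma_T).
\end{equation}
In particular $\Lambda_p(\Gamma_T)\subset C_T^*$.

\smallskip
{\it Step 2 : negligible maps.} Call a net of maps on $B(F)$ negligible if it is a finite sum of nets $X\mapsto A_p(X\ot1)B_p$, where $(A_p)$ and $(B_p)$ are bounded, and either $A_pA_p^*$ or $B_p^*B_p$ tends weakly to zero. For convex coefficients $\lambda_p$,
$$\Big\|\sum_p\lambda_pA_p(\cdot\ot1)B_p\Big\|_{cb}\le\Big\|\sum_p\lambda_pA_pA_p^*\Big\|^{1/2}\Big\|\sum_p\lambda_pB_p^*B_p\Big\|^{1/2}.$$
Apply Mazur's theorem to the sum of the finitely many weakly null positive nets. We see that every tail of a negligible net has convex combinations of arbitrarily small cb-norm.

\smallskip
{\it Step 3 : comparison with a completely positive map.} By (\ref{sym}),
$$\Lambda_p(X)=\sum_{k+l+2j\le n}r^{k+l+2j}\,U\big(g_{k+j}J_{k,j}(X_{kl}\ot S_j)J_{l,j}^*\,g_{l+j}^*\big).$$
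The operators $D_p=g_{k+j}J_{k,j}-J_{k,j}(e_k\ot e_j)$ have finite rank, are bounded in $p$, and tend $*$-strongly to zero. Hence $D_pD_p^*$ tends weakly to zero, and so does $J_{k+j}(D_pD_p^*\ot1)J_{k+j}^*$. We may therefore replace $g_{k+j}J_{k,j}$ by $J_{k,j}(e_k\ot e_j)$ in each term, and likewise on the right, at the cost of a negligible net. By associativity, the result is
$$\Lambda_p'(X)=\sum_{k+l+2j\le n}r^{k+l+2j}\,(e_kX_{kl}e_l)*U(e_jS_je_j).$$

Let $L=\sum_kr^kJ_k(\pi_k\ot1):F\ot F\to F$, which is bounded. If we drop the restriction $k+l+2j\le n$, the last sum becomes $L(eXe\ot Z_p)L^*$. This changes $\Lambda'_p$, in cb-norm, by at most
$$\delta=C^2\sum_{k+l+2j>n}r^{k+l+2j}.$$
Write $Z_p=(Z_p)_+-(Z_p)_-$. The contribution of $(Z_p)_-$ is $A_p(X\ot1)A_p^*$ with $A_p=L(e\ot(Z_p)_-^{1/2})$. Since $A_pA_p^*\le L(1\ot(Z_p)_-)L^*$, it is negligible by Lemma 4. What remains is the completely positive map
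$$\Theta_p(X)=L(eXe\ot(Z_p)_+)L^*=\sum_{k,l}r^{k+l}(e_kX_{kl}e_l)*(Z_p)_+ .$$

By Step 2, in every tail we can choose convex coefficients such that $\Lambda=\sum\lambda_p\Lambda_p$ and $\Theta=\sum\lambda_p\Theta_p$ satisfy $\|\Lambda-\Theta\|_{cb}\le2\delta$. As $\Lambda(1)=1$, we get
$$\|\Theta\|_{cb}=\|\Theta(1)\|\le1+2\delta,\qquad\|\Lambda\|_{cb}\le1+4\delta.$$

\smallskip
{\it Step 4 : conclusion.} Choose $r$ close to $1$, then $n$ large so that $\delta$ is small, and then a far enough tail. By (\ref{conv}) and Lemma 3, the maps $(1+4\delta)^{-1}\Lambda$ converge pointwise in norm to the identity on $\T$. By (\ref{onW}), they map $\Gamma_T$ into $C_T^*$ and converge pointwise on $\Gamma_T$ in $\|\cdot\|_2$. This proves the two approximation properties.

The maps $\Theta$ also converge pointwise to the identity on $\T$. Each $\Theta_p$ takes its values in $\T$. Truncating its series to $k,l\le m$ approximates it in norm by completely positive maps which factor through the matrix algebra $B(e_0F_0\oplus\dots\oplus e_mF_m)$. Hence $\T$ is nuclear.\Eproof

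\section{Strong solidity of $\Gamma_T$}

We follow the method of Ozawa and Popa \cite{OP}, in the form combining weak compactness with a boundary \cite{CS,I1}. The passage to the normal part of a bidual is as in \cite{DKP}. Since $F_n$ may be infinite dimensional, our boundary lies at infinite degree.

Let $\mathcal J$ be the norm closure of the set of operators on $F$ with finitely many nonzero entries $X_{kl}$. It is stable under multiplication by left and right creation and annihilation operators. Let $\rho(x)$ denote right multiplication by $x\in\Gamma_T$. The next lemma is known for $q$-gaussians \cite{S}.

\begin{lem}
For $X\in\T$ and $y\in C_T^*$, the commutator $[X,\rho(y)]$ belongs to $\mathcal J$.
\end{lem}

\proof Left and right creation operators commute. For $\xi,f\in H$ and $\eta\in F_n$, formula (\ref{split}) gives $[a(\xi),a_r^*(f)]\eta=(\langle\xi|\ot1)c_n(\eta\ot f)$. By (\ref{c}), this commutator lies in $\mathcal J$. We conclude by taking adjoints, products and norm limits.\Eproof

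We use \cite[Definition 3.1 and Theorem 3.5]{OP}. Let $(M,\tau)$ have the weak$^*$ CMAP, and let $Q\subset M$ be injective. Then there is a net of positive unit vectors $\eta_i\in L^2(Q\bar\ot\overline Q)$, with both marginals equal to $\tau$, such that
$$\|(v\ot\bar v)\eta_i-\eta_i\|_2\to0,\qquad\|(u\ot\bar u)\eta_i(u\ot\bar u)^*-\eta_i\|_2\to0$$
for all unitaries $v\in Q$ and all unitaries $u\in M$ normalizing $Q$.

\begin{thm}
Let $T$ be a tracial Yang-Baxter operator with $\|T\|<1$, and let $H$ be separable. If $Q\subset\Gamma_T$ is a diffuse injective von Neumann subalgebra, then the von Neumann algebra $P$ generated by its normalizer is injective.
\end{thm}

\proof Theorem 1 provides a net $(\eta_i)$ as above. View it in $F\ot\overline F$, and let $\phi$ be a weak$^*$ cluster point of the states $X\mapsto\langle\eta_i,(X\ot1)\eta_i\rangle$ on $B(F)$. Then $\phi(x)=\phi(\rho(x))=\tau(x)$ for $x\in\Gamma_T$. Moreover, $\phi$ is invariant under conjugation by the unitaries of $Q$, and by $u\rho(u^*)$ for $u$ in the normalizer.

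We first show that $\phi$ vanishes on $\mathcal J$. For a projection $f\in Q$ and $\xi\in F_n$, inequality (\ref{boz}) gives
$$\|f\xi\|\le\tau(f)^{1/2}\|W(\xi)\|\le\tau(f)^{1/2}C^{3/2}(n+1)\|\xi\|.$$
As $Q$ is diffuse, we can write $1=\sum f_j$ with finitely many projections $f_j\in Q$ of trace at most $\varepsilon$. Averaging over the unitaries $\sum\pm f_j$ gives
$$\phi(\pi_n)=\phi\Big(\sum_jf_j\pi_nf_j\Big)\le C^3(n+1)^2\varepsilon.$$
So $\phi(\pi_n)=0$ for every $n$, and $\phi(\mathcal J)=0$.

Let $(\lambda,\zeta)$ be the GNS representation of $\phi$, and let $N=\lambda(\T)''$. This algebra is injective, because $\T$ is nuclear. Let $z$ be the central projection of $(C_T^*)^{**}$ with $z(C_T^*)^{**}=\Gamma_T$, and let $z_0\in N$ be its image under the normal extension of $\lambda|_{C_T^*}$. Since $\phi=\tau$ on $C_T^*$, we have $z_0\zeta=\zeta$. The map $x\mapsto z_0\lambda(x)$ on $C_T^*$ extends to a normal unital $*$-homomorphism $\theta:\Gamma_T\to z_0Nz_0$. The normal state $\phi_0=\langle\zeta,\cdot\,\zeta\rangle$ on $N$ satisfies $\phi_0\circ\theta=\tau$, so $\theta$ is faithful.

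Let $u$ normalize $Q$, and choose contractions $u_k\in C_T^*$ with $\|u_k-u\|_2\to0$. Put $w=u\rho(u^*)$ and $w_k=u_k\rho(u_k^*)$. Then
$$\|\lambda(w_k-w)\zeta\|\le2\|u_k-u\|_2,\qquad\|\lambda(\rho(u_k^*u_k))\zeta-\zeta\|\to0.$$
For $X\in\T$, Lemma 5 shows that $w_k^*Xw_k-u_k^*Xu_k\,\rho(u_k^*u_k)\in\mathcal J$. Therefore
$$\phi(X)=\phi(w^*Xw)=\lim_k\phi(w_k^*Xw_k)=\lim_k\phi(u_k^*Xu_k)=\phi_0\big(\theta(u)^*\lambda(X)\theta(u)\big).$$
By normality, $\phi_0(\theta(u)^*Y\theta(u))=\phi_0(Y)$ for all $Y\in N$. It follows that $\phi_0(Y\theta(x))=\phi_0(\theta(x)Y)$ for all $x\in P$ and $Y\in z_0Nz_0$. The formula $\tau(E(Y)x)=\phi_0(Y\theta(x))$ then defines a conditional expectation $\theta\circ E$ from the injective algebra $z_0Nz_0$ onto $\theta(P)$. Thus $P$ is injective.\Eproof

\begin{cor}
If moreover $\dim H\ge2$, then $\Gamma_T$ is a prime ${\rm II}_1$ factor without Cartan subalgebra.
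\end{cor}

\proof It is a factor by \cite{K,Y}, and it is not injective by \cite{N}. A Cartan subalgebra would contradict Theorem 2. In a tensor product of two ${\rm II}_1$ factors equal to $\Gamma_T$, one of them would be non injective and would commute with a diffuse abelian subalgebra of the other. This also contradicts Theorem 2.\Eproof

\section{The case of the $T$-commutation relations}

In this section $2\le d=\dim H<\infty$, and $T$ need not be tracial. A representation of the $T$-relations on a Hilbert space $\K$ is a linear map $b:H\to B(\K)$ such that
$$b(e_i)^*b(e_j)=\delta_{ij}+\sum_{r,s}t_{js}^{ir}\,b(e_r)b(e_s)^*.$$
The Fock representation is $b=a^*$. Define $B_k:F_k\ot\K\to\K$ by $B_k(f_1\ot\dots\ot f_k\ot\psi)=b(f_1)\cdots b(f_k)\psi$, with $B_0=1$ and $B_k=0$ for $k<0$. The relations become
\begin{equation}\label{rel}
B_1^*B_1=1+(1\ot B_1)(T\ot1)(1\ot B_1^*).
\end{equation}
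Hence $\|B_1\|^2\le(1-q)^{-1}$, and the relations have a universal $C^*$-algebra $\mathcal W_T$. By (\ref{J}), $\|B_k\|\le M^k$ for some constant $M\ge1$. The algebra $\mathcal W_0$ is the Cuntz-Toeplitz algebra, an extension of $\mathcal O_d$ by the compact operators.

We grade polynomials in the generators by giving degree $1$ to $b(\xi)$ and degree $-1$ to $b(\xi)^*$. For a polynomial $X$, we write $X_b$ for its value in $b$, and simply $X$ for its value in the Fock representation.

\begin{lem}
Let $X$ be homogeneous of degree $s$. There are constants $m$ and $C_X$ such that, for every representation $b$ and every $k\ge0$,
$$B_k^*X_b=(X_{k,k-s}\ot1)B_{k-s}^*+\sum_{j=1}^mE_{k,j}B_{k-s+j}^*\quad\text{with}\quad\|E_{k,j}\|\le C_Xq^k.$$
\end{lem}

\proof This property is stable under sums in a given degree and under products, so it suffices to check it on generators. For $b(\xi)^*$ it holds with no error term, since $b(\xi)B_k=B_{k+1}(a^*(\xi)\ot1)$. Next, induction on $k$ from (\ref{rel}) gives
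$$B_1^*B_k=(1\ot B_{k-1})\big((c_0+\dots+c_{k-1})\ot1\big)+(1\ot B_k)(c_k\ot1)(1_k\ot B_1^*).$$
Apply $\langle\xi|\ot1$, take adjoints and use (\ref{c}). We obtain $B_k^*b(\xi)=(a^*(\xi)\ot1)B_{k-1}^*+E_kB_k^*$ with $\|E_k\|\le q^k\|\xi\|\|B_1\|$.\Eproof

\begin{thm}
Let $T$ be a Yang-Baxter operator with $\|T\|<1$, and let $2\le\dim H<\infty$. The Fock representation $\mathcal W_T\to\T$ is an isomorphism, and $\mathcal W_T\simeq\mathcal W_0$.
\end{thm}

\proof {\it Faithfulness.} Let $X$ be a selfadjoint polynomial of degree zero. Suppose that some $\mu$ lies in the spectrum of $X_b$ but not in that of $X$. Passing to the GNS representation of a state which vanishes on $(X_b-\mu)^2$, we may assume that $X_b\psi=\mu\psi$ for a unit vector $\psi$.

Put $\psi_k=B_k^*\psi$. Lemma 6 gives
$$(\mu-X_{kk}\ot1)\psi_k=\sum_{j=1}^mE_{k,j}\psi_{k+j}.$$
The operators $(\mu-X_{kk})^{-1}$ are bounded uniformly in $k$. So there is a constant $C'$ such that
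$$\|\psi_k\|\le C'q^k\max_{1\le j\le m}\|\psi_{k+j}\|\qquad(k\ge0).$$
Iterating $n$ times from $k=0$, we get $1\le C'^{\,n}q^{n(n-1)/2}M^{mn}$, which is false for large $n$.

Hence $\|X_b\|\le\|X\|$ for every polynomial $X$ of degree zero and every $b$. The Fock representation is thus isometric on the fixed point algebra of the gauge action of the circle. It is also gauge equivariant, so it is faithful.

\smallskip
{\it The quotient by the compact operators.} From here on we follow the strategy of \cite{Ku}; polar decompositions of this kind were introduced in \cite{DN}. By Lemma 2, $\pi_0=\sum_jU(S_j)\in\T$, so $\T$ contains the compact operators $K(F)$. Let $O=\T/K(F)$, and let $D\subset O$ be the fixed point algebra of the gauge action.

In the Fock representation, $B_k=J_k$ is a row with entries in $\T$. By (\ref{J}) and Lemma 1, the operators $J_k^*J_k$ and their inverses are bounded uniformly in $k$. Thus $s_k=J_k|J_k|^{-1}$ is an isometric row with entries in $\T$, and its range $\bigoplus_{n\ge k}F_n$ has finite codimension. So $x\mapsto s_k(x\ot1)s_k^*$ defines a unital embedding of $B(F_k)\simeq M_{d^k}$ into $D$.

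Let $X$ have degree zero. Lemma 6, applied to $X$ and $X^*$, shows that
$$\|J_k^*X-(X_{kk}\ot1)J_k^*\|\to0,\qquad\|[J_k^*J_k,X_{kk}\ot1]\|\to0.$$
By functional calculus, $\|s_k^*X-(X_{kk}\ot1)s_k^*\|\to0$. Therefore $X=\lim_ks_k(X_{kk}\ot1)s_k^*$ in $O$. By Glimm's local characterization \cite{G}, $D$ is a UHF algebra, and $K_0(D)=\Z[1/d]$.

The entries $v_1,\dots,v_d$ of $s_1$ have degree one and satisfy the Cuntz relations in $O$. An element $x\in O$ of degree $n\ge0$ equals $(xv_1^{*n})v_1^n$, so $D$ and $v_1$ generate $O$. The endomorphism $\alpha(x)=v_1xv_1^*$ maps $D$ onto a corner of trace $1/d$. The crossed product of a UHF algebra by a proper corner endomorphism is simple and purely infinite \cite{R}; it is also nuclear and satisfies the UCT. By simplicity, $O\simeq D\rtimes_\alpha\mathbb N$.

As $\alpha_*=1/d$ on $K_0(D)$, the Pimsner-Voiculescu sequence gives $K_1(O)=0$ and $(K_0(O),[1])=(\Z/(d-1),1)$. By the Kirchberg-Phillips theorem \cite{P}, $O\simeq\mathcal O_d$.

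\smallskip
{\it The extension.} Choose Cuntz isometries $t_1,\dots,t_d$ generating $O$. The unitary $\sum t_iv_i^*\in O$ has Fredholm index zero, because $K_1(O)=0$. So it lifts to a unitary $u\in\T$. The isometries $uv_i\in\T$ lift the $t_i$, and their ranges are orthogonal with a sum of codimension one. They define a representation $\theta$ of $\mathcal W_0$ such that $\T=\theta(\mathcal W_0)+K(F)$.

By the Wold decomposition, $\theta$ is the direct sum of the free Fock representation and a possibly zero representation of $\mathcal O_d$. By Voiculescu's absorption theorem \cite{V}, it is unitarily equivalent, modulo compact operators, to the free Fock representation. The image of the latter contains the compact operators, so $\T\simeq\mathcal W_0$.\Eproof

\end{document}
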